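\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}\newcommand{\cQ}{\mathcal Q}
\newcommand{\jet}{\operatorname{jet}_m}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\title{Unbounded Sobolev orbits for nonlinear Schr\"odinger equations in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
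We consider the defocusing Schr\"odinger equation on $\R^2$ with a time-independent periodic potential and a nonlinearity of any odd degree. For every $s>1$ and a Baire generic potential, which may be real analytic and arbitrarily small, we prove that generic solutions are unbounded in $H^s$. In particular, small data scattering in $H^s$ fails however high the degree. The same holds for the cubic equation on $\R^3$ with a potential depending on two variables. The main new step is the construction, near any potential, of Bloch bands that are flat to any prescribed order and have prescribed resonances. Wave packets carried by these bands stay in place long enough to undergo the energy cascade known on the torus.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Waves in periodic media}

The nonlinear Schr\"odinger equation with a periodic potential describes a Bose--Einstein condensate in an optical lattice, or a light beam in a photonic lattice. It lies between two problems with very different dynamics. In empty Euclidean space waves spread out, the nonlinearity dies away, and Sobolev norms stay bounded. On a torus waves interact forever, and resonances can move energy to high frequencies. A periodic medium has infinite volume, and linear waves travel through it ballistically. One may therefore expect small solutions to behave as in empty space, at least if the nonlinearity has high degree. We show that in the plane this is generically false.

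\subsection{The equation}

Let $p\ge1$ be an integer, and let $V$ be real, smooth and $2\pi\Z^2$-periodic. The Cauchy problem is
\begin{equation}\label{nls}
i\partial_tu=Hu+|u|^{2p}u,\qquad H=-\Delta+V,\qquad u(0)=u_0,\qquad x\in\R^2 .
\end{equation}
The equation is defocusing and energy subcritical. By the standard theory (see \cite{Caz}), it is globally well posed in $H^s$ for $s>1$, and $u(t)$ depends continuously on $(V,u_0)\in C^\infty(\T^2)\times H^s$. Conservation of mass and energy bounds the $H^1$ norm. The same is true for $p=1$ on $\R^3$ when $s>3/2$.

\subsection{The linearized equation}

The operator $H$ is the direct integral of the operators
$$H(k)=(-i\nabla+k)^2+V\qquad\text{on }L^2(\T^2),\quad \T^2=\R^2/2\pi\Z^2 .$$
Their eigenvalues, as functions of the quasimomentum $k$, are the Bloch bands \cite{Ku}. No band is constant, the spectrum is absolutely continuous \cite{Th}, and transport is ballistic \cite{AK}. These facts do not limit the order to which a band can be stationary at a point. If a band equals $E+O(|k-k_0|^{m+1})$, a wave packet of width $r$ built on it stays in place for times $t\ll r^{m+1}$.

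\subsection{Classes of potentials}

For $\sigma>0$, let $\cA_\sigma$ be the Banach space of real periodic functions with
$$\|V\|_{\cA_\sigma}=\sum_{l\in\Z^2}|\widehat V(l)|e^{\sigma|l|}<\infty .$$
Throughout, $\cX$ is one of the following complete metric spaces of real functions: $C^\infty(\T^2)$, one of the $\cA_\sigma$, or the space $\bigcap_\sigma\cA_\sigma$ of entire potentials. Trigonometric polynomials are dense in each of them. A set is residual if it contains a countable intersection of dense open sets.

\subsection{Results}

\begin{thm}\label{main}
Let $s>1$ and let $p\geq1$ be an integer. For every $V$ in a residual subset of $\cX$, the following holds for \eqref{nls}.
\begin{enumerate}
\item[(i)] For all $\delta,K>0$ there are $u_0\in C_c^\infty(\R^2)$ and $t>0$ with $\|u_0\|_{H^s}<\delta$ and $\|u(t)\|_{H^s}>K$.
\item[(ii)] For every $u_0$ in a residual subset of $H^s$,
$$\sup_{t\ge0}\|u(t)\|_{H^s}=\infty .$$
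\end{enumerate}
The same statements hold on $\R^3$ for $p=1$, $s>3/2$ and $V=V(x_1,x_2)$.
\end{thm}

\begin{rem}
Some comments on the statement.
\begin{itemize}
\item The linear flow is uniformly bounded on $H^s$. Hence the solutions in (ii), which include arbitrarily small ones, do not scatter in $H^s$.
\item Residual sets are dense, so $V$ can be arbitrarily small in $\cX$. One residual set serves all $p$ and countably many $s$.
\item Genericity is meant in the sense of Baire only. We obtain no rate of growth, and we do not claim that the data in (ii) lie in a weighted space.
\end{itemize}
\end{rem}

The proof has a linear and a nonlinear part. We first perturb $V$ so that finitely many bands become flat at the same $k_0$, with prescribed energies and nearly prescribed Bloch functions. We then show that wave packets on these bands follow a finite-dimensional system, which is close to the resonant system of the cubic equation on $\T^2$.

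\subsection{Growth of Sobolev norms and scattering in related models}

When $V=0$, all solutions of \eqref{nls} scatter, by Nakanishi \cite{Na} for $p\ge2$ and by Dodson \cite{Do} for $p=1$. For periodic potentials on the line, Firsova \cite{Fi} and Cuccagna \cite{Cu} proved decay at the rate $t^{-1/3}$. Cuccagna and Visciglia \cite{CV} deduced small energy scattering for nonlinearities of degree at least seven. The lack of a corresponding dispersive theory in higher dimensions is noted in \cite{KPST}. Theorem \ref{main} shows that in the plane no degree is high enough for a small data theory in $H^s$ that covers all analytic periodic potentials.

A second line of work starts from Bourgain's question \cite{Bo} on unbounded orbits for the defocusing cubic equation on $\T^2$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved growth by an arbitrarily large factor, and we use their solution of the resonant system. Their result was made quantitative in \cite{GK}, and was extended to convolution potentials in \cite{Gu}. It was extended to higher powers in \cite{GHP}, where the cubic model also appears as a leading term. Unbounded orbits were found by Hani \cite{Ha} for modified nonlinearities, by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} on $\R\times\T^d$, $d\geq2$, and by Chabert \cite{Cha} for the harmonic oscillator with a time-dependent potential. Baire's theorem was used to pass from instability to unbounded orbits in \cite{Ha,GG}. To our knowledge, Theorem \ref{main} gives the first unbounded orbits for these equations on Euclidean space with a bounded, time-independent potential.

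Degenerate critical points of bands are studied in physics as high-order van Hove singularities \cite{CB}. Those constructed here lie at high energy, so there is no conflict with the generic nondegeneracy of band edges \cite{TY}. Our construction borrows the reduction to Hill operators from high energy perturbation theory \cite{FKT,Ka}; see \cite{Wa} for trigonometric potentials in the plane. It also uses the weights of Combes and Thomas \cite{CT}, and transversality at a multiple eigenvalue as in \cite{CdV}. The wave packet approximation follows a known scheme \cite{BSTU,GMS}.

\section{Notations}

\begin{itemize}
\item We identify $\R^2$ with $\mathbb C$, so that rotations are complex numbers of modulus one.
\item Periodic functions are identified with their Fourier coefficients, and $e_n=e^{in\cdot x}$. The scalar product $\la f,g\ra$ is the mean of $\bar fg$ over $\T^2$.
\item $\mathcal P_m$ is the space of real polynomials on $\R^2$ of degree at most $m$. We write $\jet f\in\mathcal P_m$ for the Taylor polynomial of $f(\kappa)$ at $\kappa=0$.
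\item For a Hermitian matrix $G=\begin{pmatrix}G_{00}&g^*\\ g&G'\end{pmatrix}$ with $G'$ invertible, we set
$$\cS(G)=G_{00}-g^*G'^{-1}g,\qquad c(G)=(1,-G'^{-1}g).$$
Thus $Gc(G)=(\cS(G),0,\dots,0)$.
\end{itemize}

\section{Flat families and their resonant system}

\begin{df}\label{flat}
A flat family of order $m$ for $V$ consists of a point $k_0$ and finitely many distinct numbers $E_\nu\ge\frac12$, $\nu\in\cJ$, with the following properties.
\begin{enumerate}
\item[(F1)] $E_\nu$ is a simple eigenvalue of $H(k_0)$, with normalized eigenfunction $u_\nu$.
\item[(F2)] There is a smooth family $u_\nu(k)\in C^\infty(\T^2)$ with $u_\nu(k_0)=u_\nu$ and $(H(k)-E_\nu)u_\nu(k)=O(|k-k_0|^{m+1})$.
\item[(F3)] Each number $E_{\nu_1}-E_{\nu_2}+\dots+E_{\nu_{2p+1}}$ either is one of the $E_\nu$ or lies outside the spectrum of $H(k_0)$.
\end{enumerate}
\end{df}

For $z\in\mathbb C^{\cJ}$ and $w=\sum_\nu z_\nu e^{-iE_\nu t}u_\nu$, expand
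\begin{equation}\label{FE}
|w|^{2p}w=\sum_Ee^{-iEt}F_E(z,x),
\end{equation}
where $E$ runs over the numbers in (F3). The \emph{resonant system} of the family is
\begin{equation}\label{res}
i\dot z_\nu=\la u_\nu,F_{E_\nu}(z)\ra=\frac{\partial\cH}{\partial\bar z_\nu},
\end{equation}
where
\begin{equation}\label{ham}
\cH(z)=\frac1{p+1}\sum z_{\nu_1}\bar z_{\nu_2}\cdots\bar z_{\nu_{2p+2}}\,\la1,u_{\nu_1}\bar u_{\nu_2}\cdots\bar u_{\nu_{2p+2}}\ra .
\end{equation}
The sum is over the tuples with $E_{\nu_1}-E_{\nu_2}+\dots-E_{\nu_{2p+2}}=0$. The system conserves $\sum|z_\nu|^2$, so its solutions are global.

\section{A matrix model of a flat band}

Fix $m\ge1$ and let $M=\dim\mathcal P_m$.

\begin{lem}\label{pencil}
There are unit vectors $\omega_0,\dots,\omega_M$ and a Hermitian matrix $A^0$ of size $M+1$, with $(A^0)'$ invertible, such that for $D^0(\kappa)=\operatorname{diag}(\kappa\cdot\omega_j)$ the map
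$$A\longmapsto\jet\cS(A+D^0(\kappa))\in\mathcal P_m$$
vanishes at $A^0$ and has surjective differential there.
\end{lem}

\begin{proof}
Choose $y_1,\dots,y_M\in\R^2$ so that no nonzero element of $\mathcal P_m$ vanishes at $M$ of the points $0,y_1,\dots,y_M$. This is a generic condition. Let $\ell_1,\dots,\ell_M\in\mathcal P_m$ be the Lagrange basis for $y_1,\dots,y_M$. Then $\ell_j(0)\ne0$.

Fix a unit vector $\omega_0$, and take $d_0$ so large that all the numbers $w_j=d_0\ell_j(0)-\omega_0\cdot\nabla\ell_j(0)$ are nonzero. For $f\in\mathcal P_m$ we have $\sum_jw_jf(y_j)=d_0f(0)-\omega_0\cdot\nabla f(0)$. The choice $f(y)=\sum_{q\le m}(-\kappa\cdot y)^q$ gives
\begin{equation}\label{jetid}
d_0+\kappa\cdot\omega_0-\sum_{j=1}^M\frac{w_j}{1+\kappa\cdot y_j}=O(|\kappa|^{m+1}).
\end{equation}
For $j\ge1$ put $d_j=\operatorname{sgn}(w_j)/|y_j|$, $\omega_j=d_jy_j$ and $g_j=\sqrt{w_jd_j}$. Let $A^0$ have diagonal $(d_0,\dots,d_M)$, entries $A^0_{0j}=A^0_{j0}=g_j$, and zeros elsewhere. Then $\cS(A^0+D^0(\kappa))$ is the left-hand side of \eqref{jetid}.

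The derivative of its jet with respect to $g_j$ is a nonzero multiple of $\jet(1+\kappa\cdot y_j)^{-1}$. These $M$ jets are independent. Indeed, a relation with coefficients $\alpha_j$ gives $\sum_j\alpha_jf(y_j)=0$ for all $f\in\mathcal P_m$, hence $\alpha_j=0$.
\end{proof}

We fix these objects, and write $(c_0,\dots,c_M)=c(A^0)/|c(A^0)|$.

\section{The main steps and plan of the proof}

Let $V_0$ be a real trigonometric polynomial. Adding a constant to $V$ only changes the phase of $u$, so we may assume that $V_0$ has mean zero. Let $\Gamma_0\subset\Z^2\setminus\{0\}$ be a finite, nonempty, symmetric set containing the frequencies of $V_0$.

Consider finitely many nonzero vectors $a_\nu\in\Z^2$, $\nu\in\cJ$, of distinct lengths, and rotations $R_0,\dots,R_M$ with $a_{\nu j}:=R_ja_\nu\in\Z^2$. Let $\cN\subset\Z\setminus\{0\}$ be a finite set containing all the $|a_\nu|^2$. We use two hypotheses.
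\begin{enumerate}
\item[(H1)] The $a_{\nu j}$ are pairwise non-parallel, and the differences $a_{\nu j}-a_{\nu j'}$, $j\ne j'$, are pairwise distinct.
\item[(H2)] If $N\in\cN$ and $l\in\Gamma_0$, then $N|l|^2$ is not a square. If $N\in\cN$ and $N|a_\nu|^2$ is a square, then $N=|a_\nu|^2$.
\end{enumerate}

\begin{prop}[Flat bands]\label{P1}
For each $\beta>0$ there is $\beta'>0$, depending only on $\beta$ and $m$, with the following property. Assume (H1), (H2) and $|R_j-\omega_j|<\beta'$, and let $\sigma>0$. Then there are a real trigonometric polynomial $V$ with $\|V-V_0\|_{\cA_\sigma}<\beta$, a point $k_0$, an integer $L\geq1$ and $\mu\in(0,\frac18)$ such that:
\begin{itemize}
\item the numbers $E_\nu=L^2|a_\nu|^2-\mu$ satisfy (F1) and (F2), with
$$\Big\|u_\nu-\sum_{j}c_je^{iLa_{\nu j}\cdot x}\Big\|_\infty<\beta;$$
\item if $N\in\cN$ is not one of the $|a_\nu|^2$, then $L^2N-\mu$ is not in the spectrum of $H(k_0)$.
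\end{itemize}
\end{prop}

\begin{prop}[Growth for the resonant system]\label{P2}
Let $s>1$, $m\ge1$ and $\sigma,\beta,K>0$. There is a real trigonometric polynomial $V$ with $\|V-V_0\|_{\cA_\sigma}<\beta$ that has a flat family of order $m$ for which some solution of \eqref{res} satisfies, at some $T>0$,
\begin{equation}\label{growth}
\sum_\nu E_\nu^s|z_\nu(T)|^2>K\sum_\nu E_\nu^s|z_\nu(0)|^2 .
\end{equation}
\end{prop}

\begin{prop}[Approximation]\label{P3}
Suppose that $V\in\cA_1$ has a flat family of order $2p$ with a solution satisfying \eqref{growth}. For every $\delta>0$ there are $u_0\in C_c^\infty$ and $t>0$ with
$$\|u_0\|_{H^s}<\delta,\qquad\|u(t)\|_{H^s}\ge C^{-1}\sqrt K\,\delta .$$
The constant $C$ depends only on $s$ and on an upper bound for $\|V\|_{\cA_1}$. The same holds on $\R^3$ for $p=1$ and $s>3/2$, if the order is $6$.
\end{prop}

These propositions are proved in Sections \ref{secflat}, \ref{secgrowth} and \ref{secapprox}. Theorem \ref{main} is deduced in Section \ref{secbaire}. The appendix states the two results we quote and proves an elementary lemma on Bloch norms.

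\section{Construction of flat bands}\label{secflat}

We first turn each $E_\nu$ into an eigenvalue of multiplicity $M+1$, and then split it according to Lemma \ref{pencil}. We abbreviate $J=(\nu,j)$.

\subsection{Tuning the energies}

Let $l_J$ be a primitive vector of $\Z^2$ orthogonal to $a_J$, and let $\Gamma=\Gamma_0\cup\{\pm l_J\}_J$. Since $|l_J|/|a_J|$ is rational, (H2) has the following consequence. For positive $N\in\cN$ and $l\in\Gamma$, the number $\sqrt N|l|$ is irrational, except when $N=|a_J|^2$ and $l=\pm l_J$ for some $J$. In that case it is the integer $|\det(a_J,l_J)|$. Also, $l_J\notin\Gamma_0$.

By Weyl's equidistribution theorem, there are $c_*>0$ and infinitely many integers $L$ such that $\operatorname{dist}(L\sqrt N|l|,\Z)\ge c_*$ in all the irrational cases. We only use such $L$, and $o(1)$ refers to $L\to\infty$.

On $\ell^2(\Z)$ consider the Hill operators
$$(h_J(\eta)\varphi)(q)=|l_J|^2q^2\varphi(q)+\eta\big(\varphi(q+1)+\varphi(q-1)\big).$$
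For $|\eta|\le\frac18$, the compression of $h_J(\eta)$ to $q\ne0$ is at least $\frac34$. So at most one eigenvalue lies below $\frac34$. The lowest eigenvalue is $\lambda_J(\eta)=-2\eta^2/|l_J|^2+O(\eta^4)$.

Fix a small $\mu>0$. Then fix $\theta\in\R^2$ with
$$\theta\cdot a_J\ne0\ \text{ for all }J,\qquad 8\sqrt N|\theta|\le\mu\ \text{ for all positive }N\in\cN .$$
Define small numbers $\eta_J>0$ by
\begin{equation}\label{tune}
\lambda_J(\eta_J)=-\mu-2\theta\cdot a_J .
\end{equation}
Then $\eta_J=O(\sqrt\mu)$ and $\lambda_J'(\eta_J)\ne0$. The ground state $\varphi_J$ of $h_J(\eta_J)$, normalized by $\varphi_J(0)=1$, satisfies $\sum_{q\ne0}|\varphi_J(q)|=O(\sqrt\mu)$.

Set $k_0=\theta/L$ and $n_J=La_J$. For a collection $Z=(Z^\nu)_{\nu\in\cJ}$ of Hermitian matrices of size $M+1$, define the real trigonometric polynomial
$$V_Z=V_0+2\sum_{\nu,j}(\eta_{\nu j}+Z^\nu_{jj})\cos(l_{\nu j}\cdot x)+\sum_\nu\sum_{j\ne j'}Z^\nu_{jj'}\,e^{i(n_{\nu j}-n_{\nu j'})\cdot x}.$$

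\subsection{Separation of the resonant frequencies}

If $N\in\cN$ is negative, then $L^2N-\mu$ lies below the spectrum for large $L$ and bounded $Z$. So fix a positive $N\in\cN$, and put
$$\cT=\cT(Z,k)=(-i\nabla+k)^2+V_Z-(L^2N-\mu),\qquad B=\big\{n\in\Z^2:\ \big||n|^2-L^2N\big|\le L^{1/4}\big\}.$$
Unless stated otherwise, $k=k_0$. If $N=|a_\nu|^2$, let $P$ be the projection onto the span of $e_{n_{\nu0}},\dots,e_{n_{\nu M}}$, and define the \emph{segments}
$$I^\pm_J=\{\pm n_J+ql_J:\ q\in\Z,\ q^2|l_J|^2\le L^{1/4}\}\subset B,\qquad J=(\nu,j).$$
By (H1) their mutual distances are $\gtrsim L$. For the other values of $N$ there are no segments, and $P=0$. Write $P^\perp=1-P$ and $\cT_\perp=P^\perp\cT P^\perp$.

\begin{lem}\label{sep}
Let $L$ be large. If $n,n+l\in B$ and $l\in\Gamma$, then both points lie in the same segment $I_J^\pm$, and $l=\pm l_J$.
\end{lem}

\begin{proof}
We have $|n\cdot l|\lesssim L^{1/4}$. Hence
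$$\det(n,l)^2=|n|^2|l|^2-(n\cdot l)^2=L^2N|l|^2+O(L^{1/2}),$$
and the integer $|\det(n,l)|$ equals $L\sqrt N|l|+O(L^{-1/2})$. By the choice of $L$, this forces $N=|a_J|^2$, $l=\pm l_J$ and $|\det(n,l_J)|=|\det(n_J,l_J)|$. Thus $n\in\pm n_J+\Z l_J$.
\end{proof}

In the rest of this section, vector and operator norms are those of $\ell^1(\Z^2)$.

\begin{lem}\label{inv}
There are $r_0,C>0$ such that the following holds for every $\sigma'>0$ and all sufficiently large $L$. Let $Z$ be diagonal with $|Z|\le r_0$. Let $w:\Z^2\to\R$ be bounded, $\sigma'$-Lipschitz, and constant on each segment. Then
$$\|e^w\cT_\perp^{-1}e^{-w}\|\le C,\qquad\|\cT_\perp^{-1}\mathbf 1_{B^c}\|\le CL^{-1/4}.$$
\end{lem}

\begin{proof}
Split $e^w\cT_\perp e^{-w}$ into blocks according to $B$ and $B^c$. Its off-diagonal part has norm at most $\|V_Z\|_{\cA_{\sigma'}}$, which is bounded independently of $L$. On $B^c$ the diagonal entries have modulus at least $L^{1/4}/2$. So the block on $B^c$ has an inverse of norm $O(L^{-1/4})$.

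By Lemma \ref{sep}, the block on $B$ is unchanged by the conjugation, and is a direct sum of blocks of three kinds.
\begin{itemize}
\item A point $n$ outside the segments gives the scalar $(|n|^2-L^2N)+\mu+2n\cdot\theta/L+o(1)$. It belongs to $\Z+[\mu/2,3\mu/2]$, so its modulus is at least $\mu/2$.
\item On $I_J^+\setminus\{n_J\}$ we find a compression of $h_J(\eta_J+Z^\nu_{jj})+\mu+2\theta\cdot a_J+o(1)$ to a set not containing $q=0$. It is at least $\frac12$.
\item On $I_J^-$ we find the compression of $h_J(\eta_J+Z^\nu_{jj})+\mu-2\theta\cdot a_J+o(1)$ to $q^2|l_J|^2\le L^{1/4}$. By \eqref{tune}, its lowest eigenvalue is $-4\theta\cdot a_J+O(r_0)+o(1)$. Its other eigenvalues are at least $\frac12$.
\end{itemize}
For small $r_0$, all these blocks have uniformly bounded inverses on $\ell^2$. The bound also holds on $\ell^1$, since for a segment block $h$ we have
$$\|\varphi\|_{\ell^1}\lesssim\|(1+q^2)\varphi\|_{\ell^2}\lesssim\|h\varphi\|_{\ell^2}+\|\varphi\|_{\ell^2}\lesssim\|h\varphi\|_{\ell^1}.$$
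The Schur complement onto $B$ differs from the block on $B$ by $O(L^{-1/4})$. The block inversion formula now gives both estimates.
\end{proof}

After decreasing $r_0$, a Neumann series gives $\|\cT_\perp^{-1}\|\le2C$ for all $|Z|\le r_0$, diagonal or not. Eigenfunctions are smooth, hence in $\ell^1$. The case $P=0$ therefore proves the second assertion of Proposition \ref{P1} for every $V_Z$ with $|Z|\le r_0$.

\subsection{The effective matrices}

Now let $N=|a_\nu|^2$, and define
$$\psi_{\nu j}=e_{n_{\nu j}}-\cT_\perp^{-1}P^\perp V_Ze_{n_{\nu j}},\qquad\cM^\nu_{jj'}=\la e_{n_{\nu j}},\cT\psi_{\nu j'}\ra=\la\psi_{\nu j},\cT\psi_{\nu j'}\ra .$$
These depend analytically on $(Z,k)$ for $|Z|<r_0$ and $k$ near $k_0$. The $\psi_{\nu j}$ are smooth by elliptic regularity, and $P^\perp\cT\psi_{\nu j}=0$. The matrix $\cM^\nu$ is Hermitian, and $\alpha\mapsto\sum_j\alpha_j\psi_{\nu j}$ maps $\ker\cM^\nu$ isomorphically onto $\ker\cT$. Any derivative $\partial$ in $Z$ or $k$ satisfies $P\partial\psi_{\nu j}=0$, so
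\begin{equation}\label{HF}
\partial\cM^\nu_{jj'}=\la\psi_{\nu j},(\partial\cT)\psi_{\nu j'}\ra .
\end{equation}
At $k=k_0$, the first and second derivatives in $Z$ of $\psi_J$ and of $\cM=(\cM^\nu)_\nu$ are bounded uniformly in $L$.

\begin{lem}\label{limit}
Let $\widetilde\psi_J=\sum_{q^2|l_J|^2\le L^{1/4}}\varphi_J(q)e_{n_J+ql_J}$. At $Z=0$ and $k=k_0$,
$$\psi_J=\widetilde\psi_J+o(1),\qquad\cM=o(1),\qquad d_Z\cM=\mathcal L+o(1).$$
Here $\mathcal L$ fixes the off-diagonal entries and multiplies $Z^\nu_{jj}$ by $\lambda_J'(\eta_J)\|\varphi_J\|_{\ell^2}^2\neq0$.
\end{lem}

\begin{proof}
By Lemma \ref{sep} and \eqref{tune}, $\mathbf 1_B\cT\widetilde\psi_J=o(1)$. Also $\mathbf 1_{B^c}\cT\widetilde\psi_J=O(1)$. Lemma \ref{inv} then gives
$$\psi_J-\widetilde\psi_J=-\cT_\perp^{-1}P^\perp\cT\widetilde\psi_J=o(1).$$
Since the vectors $\cT e_{n_{\nu j}}$ are bounded, it follows that $\cM=o(1)$.

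For the differential, replace $\psi$ by $\widetilde\psi$ in \eqref{HF}. Multiplication by $2\cos(l_J\cdot x)$ connects none of the segments to another, and connects only $I_J^+$ to itself among the $I^+$. There it contributes $\lambda_J'(\eta_J)\|\varphi_J\|_{\ell^2}^2+o(1)$. By (H1), multiplication by $e^{i(n_{\nu j}-n_{\nu j'})\cdot x}$ contributes only to $\cM^\nu_{jj'}$. Since $l_{\nu j}$ and $l_{\nu j'}$ are not parallel, that contribution is $\varphi_{\nu j}(0)\varphi_{\nu j'}(0)=1$.
\end{proof}

\subsection{Eigenvalues of high multiplicity}

By Lemma \ref{limit} and the inverse function theorem, for large $L$ there is $Z_L=o(1)$ with
$$\cM(Z_L,k_0)=0,\qquad d_Z\cM(Z_L,k_0)=\mathcal L+o(1).$$
Split $Z_L=Z^{\rm d}+Z^{\rm o}$ into its diagonal and off-diagonal parts. Since $Z^{\rm o}$ multiplies frequencies of size $L$, we must show that it is exponentially small.

Let $4\gamma>0$ be the least distance between the points $\pm a_J$. For $j\ne j'$, use Lemma \ref{inv} with
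$$w(n)=\sigma'\min\big\{(|n-n_{\nu j'}|-\gamma L)_+,\ \gamma L\big\}.$$
This weight vanishes within distance $\gamma L$ of $n_{\nu j'}$, and equals $\sigma'\gamma L$ near the other segments. With $V=V_{Z^{\rm d}}$ we get
$$|\cM^\nu_{jj'}(Z^{\rm d},k_0)|=\big|\la P^\perp Ve_{n_{\nu j}},\cT_\perp^{-1}P^\perp Ve_{n_{\nu j'}}\ra\big|\lesssim e^{-\sigma'\gamma L}.$$
The off-diagonal part of $\cM(Z_L,k_0)-\cM(Z^{\rm d},k_0)$ is $Z^{\rm o}+o(|Z^{\rm o}|)$. Hence $|Z^{\rm o}|\lesssim e^{-\sigma'\gamma L}$. Choosing $\sigma'\gamma>2\sigma\max|a_\nu|$, we obtain
\begin{equation}\label{close}
\|V_{Z_L}-V_0\|_{\cA_\sigma}=O(\sqrt\mu)+o(1).
\end{equation}

Next we compute $D^\nu(\kappa)=\kappa\cdot\nabla_k\cM^\nu(Z_L,k_0)$. At $Z_L$ we still have $\psi_J=\widetilde\psi_J+o(1)$. The equation $\cT\psi_J=0$ gives $\||n+k_0|^2\psi_J\|\lesssim L^2$, hence $\||n+k_0|\psi_J\|\lesssim L$. By \eqref{HF},
$$D^\nu(\kappa)=2L\Big(\operatorname{diag}\big(\|\varphi_{\nu j}\|_{\ell^2}^2\,\kappa\cdot a_{\nu j}\big)+o(1)|\kappa|\Big).$$
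The linear substitution $\kappa=\kappa'a_\nu/(2L|a_\nu|^2)$, with complex multiplication, turns $2L\kappa\cdot a_{\nu j}$ into $\kappa'\cdot R_j$. In the variable $\kappa'$, therefore, $D^\nu$ is as close as we wish to $D^0$, provided that $\beta'$ and $\mu$ are small and $L$ is large.

By Lemma \ref{pencil} and the implicit function theorem, there are matrices $A^\nu_*$, as close as we wish to $A^0$, at which $A\mapsto\jet\cS(A+D^\nu(\kappa))$ vanishes and has surjective differential. We now fix $\beta'$, then $\mu$ and $\theta$, and then $L$.

\subsection{Splitting the eigenvalues}

Let $A\mapsto Z(A)$ be the local inverse of $\cM(\cdot,k_0)$, with $Z(0)=Z_L$. For $A=(A^\nu)_\nu$ put
$$G^\nu(\epsilon,A,\kappa)=\epsilon^{-1}\cM^\nu\big(Z(\epsilon A),k_0+\epsilon\kappa\big).$$
This function extends analytically to $\epsilon=0$, where it equals $A^\nu+D^\nu(\kappa)$. By the implicit function theorem, for small $\epsilon\ne0$ there is $A=(A^\nu_*)_\nu+O(\epsilon)$ with $\jet\cS(G^\nu(\epsilon,A,\cdot))=0$ for all $\nu$. Set $Z_*=Z(\epsilon A)$ and $V=V_{Z_*}$. Since $\cS$ is homogeneous of degree one,
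$$\cS(\cM^\nu(Z_*,k))=O(|k-k_0|^{m+1}).$$
In particular, the kernel of $\cM^\nu(Z_*,k_0)=\epsilon A^\nu$ is the line spanned by $c(A^\nu)$. This proves (F1).

The function $\Psi_\nu(k)=\sum_jc(\cM^\nu(Z_*,k))_j\,\psi_{\nu j}(Z_*,k)$ satisfies
$$(H(k)-E_\nu)\Psi_\nu(k)=\cS(\cM^\nu(Z_*,k))\,e_{n_{\nu0}}.$$
This proves (F2), with $u_\nu(k)=\Psi_\nu(k)/\|\Psi_\nu(k_0)\|_{L^2}$.

Finally, $c(A^\nu)$ is close to $c(A^0)$, and $\|\psi_J-e_{n_J}\|_{\ell^1}=O(\sqrt\mu)+o(1)+O(\epsilon)$. This gives the estimate on $u_\nu$. The estimate on $V-V_0$ follows from \eqref{close}, because $Z_*\to Z_L$ as $\epsilon\to0$. Proposition \ref{P1} is proved. \qed

\section{Growth for the resonant system}\label{secgrowth}

\subsection{A limiting Hamiltonian}

Apply Theorem \ref{toy} with the constant $K_1=2^sK$, to obtain $\Lambda$, $b$ and $T_0$. Let $\cJ=\Lambda\cup\{*\}$. The extra mode $*$ will carry most of the mass at a much lower frequency. Its role is to reduce every power to the cubic one.

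Call a tuple $(\nu_1,\dots,\nu_{2p+2})$ \emph{balanced} if $*$ occurs equally often in odd and even places, and the remaining indices, with the signs of their places, satisfy $\sum\pm\nu=0$ and $\sum\pm|\nu|^2=0$. Let $\xi_j\in\T^2$ and $\vartheta_j,\vartheta_j^*\in\R/2\pi\Z$ be independent uniform random variables, and set
$$U_\nu=\sum_jc_je^{i(\nu\cdot\xi_j+\vartheta_j)}\quad(\nu\in\Lambda),\qquad U_*=\sum_jc_je^{i\vartheta_j^*}.$$
Define $\cH^0$ by formula \eqref{ham}, with the sum taken over balanced tuples and with coefficients $\mathbb E[U_{\nu_1}\bar U_{\nu_2}\cdots\bar U_{\nu_{2p+2}}]$. Since $U_*$ is independent of the other $U_\nu$,
$$\cH^0=\frac1{p+1}\sum_{q=0}^{p+1}\binom{p+1}{q}^2\,\mathbb E|U_*|^{2(p+1-q)}\;|z_*|^{2(p+1-q)}\,W_q(z_\Lambda).$$
Here $W_q$ is homogeneous of degree $2q$ and invariant under a common phase rotation. We have $W_0=1$ and $W_1=\mathfrak m:=\sum_\Lambda|z_\nu|^2$.

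To compute $W_2$, let $\varsigma=\sum|c_j|^4>0$. The expectation $\mathbb E[U_{\nu_1}\bar U_{\nu_2}U_{\nu_3}\bar U_{\nu_4}]$ equals $\varsigma$ for a nondegenerate rectangle. It equals $1$ if the indices form two distinct pairs, each with one odd and one even place. It equals $2-\varsigma$ if all four indices coincide. Hence $W_2=2\mathfrak m^2+\varsigma\cQ$, with $\cQ$ as in \eqref{Q}. Consequently, for a function $\cH_1$ and a constant $\lambda>0$,
$$\cH^0=\cH_1(|z_*|^2,\mathfrak m)+\tfrac\lambda2|z_*|^{2p-2}\cQ(z_\Lambda)+(\text{terms of degree}\ge6\text{ in }z_\Lambda).$$

The flow of $\cH^0$ conserves $|z_*|$ and $\mathfrak m$. Let $z^0$ be its solution with $z^0_*(0)=1$ and $z^0_\Lambda(0)=\rho\,b(0)$. Write $z^0_\Lambda(\tau)=\rho e^{-i\Omega\tau}\tilde b(\lambda\rho^2\tau)$, where $\Omega=\partial_{\mathfrak m}\cH_1$ is constant in time. Then $\tilde b$ solves the equation of Theorem \ref{toy} up to an error $O(\rho^2)$. For small $\rho$, which we now fix, and $T=T_0/(\lambda\rho^2)$, it follows that
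\begin{equation}\label{g0}
\sum_{\nu\in\Lambda}|\nu|^{2s}|z^0_\nu(T)|^2>K_1\sum_{\nu\in\Lambda}|\nu|^{2s}|z_\nu^0(0)|^2 .
\end{equation}

\subsection{Choice of the frequencies}

For $(v,v_*)\in\Q^2\times\Q^2$ put $a_\nu=\nu+v$ for $\nu\in\Lambda$, and $a_*=v_*$. If $(v,v_*)$ is small enough, \eqref{g0} gives
\begin{equation}\label{g1}
\sum_{\nu\in\cJ}|a_\nu|^{2s}|z^0_\nu(T)|^2>K_1\sum_{\nu\in\cJ}|a_\nu|^{2s}|z_\nu^0(0)|^2 .
\end{equation}
Let $\gamma$ range over the vectors in $\Z^\cJ$ with $\sum|\gamma_\nu|\le2p+2$. Put $N_\gamma=\sum\gamma_\nu|a_\nu|^2$ and $\cN=\{N_\gamma:\sum\gamma_\nu=1\}$. Outside the zero set of a nonzero polynomial in $(v,v_*)$, the $a_\nu$ are pairwise non-parallel, and the following holds.
\begin{enumerate}
\item[(a)] $\sum\gamma_\nu a_\nu=0$ if and only if $\gamma_*=0$, $\sum_\Lambda\gamma_\nu=0$ and $\sum_\Lambda\gamma_\nu\nu=0$. Moreover, $N_\gamma=0$ if and only if these conditions hold and $\sum_\Lambda\gamma_\nu|\nu|^2=0$.
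\end{enumerate}
In particular the $|a_\nu|$ are nonzero and distinct, and $0\notin\cN$.

We next arrange (H2). If $\sum\gamma_\nu=1$, the polynomial $N_\gamma(v,v_*)$ has quadratic part $(1-\gamma_*)|v|^2+\gamma_*|v_*|^2$, which has rank at least two. So $N_\gamma|l|^2$ is not a square in $\Q[v,v_*]$. The polynomial $|a_\nu|^2$ is irreducible over $\Q$. Hence, if $N_\gamma|a_\nu|^2$ is a square, then $N_\gamma$ is a constant multiple of $|a_\nu|^2$, and the quadratic parts show that the constant is $1$. By Theorem \ref{hilbert}, we can choose a rational point $(v,v_*)$ satisfying \eqref{g1}, (a), the non-parallelism and (H2), with squares understood in $\Q$.

Let $\beta$ be small, and let $\beta'$ be given by Proposition \ref{P1}. Choose rational rotations $R_j$ with $|R_j-\omega_j|<\beta'$ such that $R_ja_\nu$ and $R_{j'}a_{\nu'}$ are never parallel for $j\ne j'$, and such that the following holds.
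\begin{enumerate}
\item[(b)] For integers $\gamma_{\nu j}$ with $\sum|\gamma_{\nu j}|\le2p+2$, the relation $\sum_jR_j\sum_\nu\gamma_{\nu j}a_\nu=0$ holds only if each inner sum vanishes.
\end{enumerate}
This is possible because we exclude finitely many closed nowhere dense subsets of $(S^1)^{M+1}$, and rational rotations are dense. Since $2p+2\ge4$ and the $|a_\nu|$ are distinct, (b) gives the second half of (H1). Finally, multiply all the $a_\nu$ by a common denominator, so that $a_\nu$ and $R_ja_\nu$ lie in $\Z^2$. All the preceding properties are preserved.

\subsection{Conclusion}

Apply Proposition \ref{P1}. Each alternating sum of $2p+1$ energies has the form $L^2N-\mu$ with $N\in\cN$. So (F3) holds, and we have a flat family of order $m$.

By (a), the tuples occurring in \eqref{ham} are exactly the balanced ones. Replace each $u_\nu$ in \eqref{ham} by $\sum_jc_je^{iLR_ja_\nu\cdot x}$. By (a) and (b), a product of these exponentials has nonzero mean exactly when the corresponding product of random phases has nonzero expectation. So this replacement yields $\cH^0$. The coefficients of $\cH$ and $\cH^0$ therefore differ by $O(\beta)$, with a constant depending only on $m$ and $p$.

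The objects $\cH^0$, $z^0$, $T$ and the ratios $|a_\nu|/|a_{\nu'}|$ were fixed before $\beta$. For small $\beta$, the solution of \eqref{res} with datum $z^0(0)$ thus satisfies \eqref{g1} as well. Since $\frac12L^2|a_\nu|^2\le E_\nu\le L^2|a_\nu|^2$, we obtain \eqref{growth}. Proposition \ref{P2} is proved. \qed

\section{Approximation by wave packets}\label{secapprox}

Here $V$ and the flat family are fixed, $m=2p$, and the width $r$ tends to infinity. The amplitude is $\varepsilon=\delta_1/r$, where $\delta_1>0$ is fixed. Implicit constants may depend on everything except $r$. With the spaces $Y_q$ of the appendix, we use the norm
$$\|f\|_*=\|f\|_{Y_1}+\varepsilon\|f\|_{H^s}.$$
By Lemma \ref{bloch}, uniformly in $r$, this is an algebra norm, $e^{-itH}$ is bounded for it, and functions of the form $\Phi(x/r)e^{ik_0\cdot x}g(x)$ have norm $O(1)$.

\subsection{The approximate solution}

Choose $\chi\in C_c^\infty(\R^2)$ with $0\le\chi\le1$ and $0<\int\chi^2\le2|\{\chi=1\}|$. By homogeneity,
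$$\zeta_\nu(\tau,y)=\chi(y)\,z_\nu\big(\chi(y)^{2p}\tau\big)$$
solves \eqref{res} for each $y$. By \eqref{growth},
\begin{equation}\label{g2}
\sum_\nu E_\nu^s\|\zeta_\nu(T)\|_{L^2}^2\ge\frac K2\sum_\nu E_\nu^s\|\zeta_\nu(0)\|_{L^2}^2>0 .
\end{equation}

For $\Phi\in C_c^\infty$ define the packet
$$\Pi_\nu\Phi(x)=e^{ik_0\cdot x}\sum_{|\alpha|\le m}\frac{r^{-|\alpha|}}{\alpha!}\big((-i\nabla)^\alpha\Phi\big)(x/r)\;\partial_k^\alpha u_\nu(k_0)(x).$$
On functions $e^{ik_0\cdot x}f(x/r,x)$, the operator $H$ acts on $f(y,x)$ as $H(k_0-ir^{-1}\nabla_y)$. By (F2), applying $H(k_0+\kappa)-E_\nu$ to the Taylor polynomial of order $m$ of $u_\nu(k_0+\kappa)$ leaves only terms of degree $m+1$ and $m+2$ in $\kappa$. Hence
\begin{equation}\label{packet}
\|(H-E_\nu)\Pi_\nu\Phi\|_*\lesssim r^{-m-1},\qquad\|\Pi_\nu\Phi-\Phi(x/r)e^{ik_0\cdot x}u_\nu\|_*\lesssim r^{-1}.
\end{equation}

Let $F_E^\perp$ be the component of $F_E$ in \eqref{FE} orthogonal to $\ker(H(k_0)-E)$. By (F1) and (F3), $F_E-F_E^\perp$ equals $\la u_\nu,F_{E_\nu}\ra u_\nu$ if $E=E_\nu$, and vanishes otherwise. Solve
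$$(E-H(k_0))\,w_E(z,\cdot)=F_E^\perp(z,\cdot),$$
with $w_E$ polynomial in $(z,\bar z)$ and smooth in $x$. With $\tau=\varepsilon^{2p}t\in[0,T]$, set
$$U=\varepsilon\sum_\nu e^{-iE_\nu t}\,\Pi_\nu\zeta_\nu(\tau)+\varepsilon^{2p+1}e^{ik_0\cdot x}\sum_Ee^{-iEt}\,w_E\big(\zeta(\tau,x/r),x\big).$$
Then $\|U\|_*\lesssim\varepsilon$. The leading part of $(i\partial_t-H)U-|U|^{2p}U$ is
$$\varepsilon^{2p+1}e^{ik_0\cdot x}\Big[\sum_\nu e^{-iE_\nu t}\,i\partial_\tau\zeta_\nu\,u_\nu+\sum_Ee^{-iEt}\big(F_E^\perp-F_E\big)\Big],$$
and it vanishes by \eqref{res}. The remaining terms come from \eqref{packet}, from derivatives in $\tau$ or $y$ of $w_E$, and from the appearance of $w_E$ in the nonlinearity. Therefore
\begin{equation}\label{resid}
\|(i\partial_t-H)U-|U|^{2p}U\|_*\lesssim\varepsilon r^{-m-1}+\varepsilon^{2p+1}(r^{-1}+\varepsilon^{2p})\lesssim\varepsilon^{2p+1}r^{-1}.
\end{equation}

\subsection{Estimate of the error}

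Let $u$ solve \eqref{nls} with $u_0=U(0)\in C_c^\infty$, and let $f=u-U$. As long as $\|f\|_*\le\varepsilon$, Duhamel's formula gives
$$\|f(t)\|_*\lesssim\varepsilon^{2p}\int_0^t\|f(t')\|_*\,dt'+\varepsilon^{2p+1}r^{-1}t .$$
By Gronwall's inequality and continuity, $\|f\|_*\lesssim\varepsilon/r$ on $[0,T\varepsilon^{-2p}]$ for large $r$. On this interval we thus have
$$\Big\|u(t)-\varepsilon\sum_\nu e^{-iE_\nu t}\zeta_\nu(\tau,x/r)\,e^{ik_0\cdot x}u_\nu\Big\|_{H^s}\lesssim r^{-1}.$$
By Lemma \ref{bloch}(iv), $\|u(t)\|_{H^s}^2$ is comparable to $\delta_1^2\sum E_\nu^s\|\zeta_\nu(\tau)\|_{L^2}^2$, up to an error that tends to zero. The comparison constant depends only on $s$ and on a bound for $\|V\|_{\cA_1}$. Choose $\delta_1$ so that the resulting upper bound at $t=0$ equals $\delta^2/2$. Then \eqref{g2} proves Proposition \ref{P3} on $\R^2$.

\subsection{The cubic equation in three dimensions}

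Let $p=1$ and $m=6$. Take $\chi\in C_c^\infty(\R^3)$, and evaluate the envelopes at $(x_1/r,x_2/r,x_3/r_3)$, where
$$r=\varepsilon^{-1/3},\qquad r_3=\delta_1^2\varepsilon^{-4/3},\qquad\varepsilon\to0 .$$
The $L^2$ scale of a packet is now $r\sqrt{r_3}=\delta_1/\varepsilon$, as before, and we keep the same norm $\|\cdot\|_*$. The derivatives in $x_3$ add $\varepsilon r_3^{-2}$ to the middle expression in \eqref{resid}. The total is
$$\varepsilon r^{-7}+\varepsilon r_3^{-2}+\varepsilon^3(r^{-1}+\varepsilon^2)\lesssim\varepsilon^3r^{-1}.$$
The solution is smooth, so $t\mapsto\|f(t)\|_*$ is continuous. The rest of the argument is unchanged. \qed

\section{Unbounded orbits}\label{secbaire}

We now prove Theorem \ref{main}. For $n\ge1$, let $\mathcal O_n$ be the set of $V\in\cX$ for which there are $u_0\in C_c^\infty$ and $t>0$ with $\|u_0\|_{H^s}<1/n$ and $\|u(t)\|_{H^s}>n$. This set is open by continuous dependence.

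It is also dense. Given a trigonometric polynomial $V_0$, any $\sigma\geq1$ and any $\beta\le1$, Proposition \ref{P2} provides $V$ within $\beta$ of $V_0$ in $\cA_\sigma$, with $K$ as large as we like. The constant $C$ in Proposition \ref{P3} then depends only on $s$ and $V_0$. Taking $\delta=1/n$ and $K>C^2n^4$, we get $V\in\mathcal O_n$. So (i) holds on the residual set $\bigcap_n\mathcal O_n$.

Fix $V$ in this set. For each $K$, the set
$$\mathcal F_K=\{u_0\in H^s:\ \sup_{t\ge0}\|u(t)\|_{H^s}\le K\}$$
is closed. Suppose that it contains a ball with center $w_0$ and radius $\delta$. By (i), there is a solution $u$ with $\|u_0\|_{H^s}<\delta$ and $\|u(t_1)\|_{H^s}>K$ for some $t_1>0$.

For $y\in2\pi\Z^2$ we have $w_0+u_0(\cdot-y)\in\mathcal F_K$. These translations commute with the flow. So the solution $u^y$ with datum $u_0+w_0(\cdot+y)$ is bounded by $K$ in $H^s$, and $\partial_tu^y$ is bounded in $H^{s-2}$.

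As $|y|\to\infty$, the data converge weakly to $u_0$. A subsequence of $u^y$ converges in $C([0,t_1];L^2_{\rm loc})$ to a solution with datum $u_0$ that is bounded by $K$ in $H^s$. Since $H^s\subset L^\infty$, the $L^2$ estimate for differences shows that this solution is $u$. This contradicts $\|u(t_1)\|_{H^s}>K$.

Thus every $\mathcal F_K$ is nowhere dense, and (ii) follows. The same argument applies on $\R^3$. \qed

\section{Appendix: analytical tools}

\subsection{The cascade on the torus}

For a finite set $\Lambda\subset\Z^2$, let
\begin{equation}\label{Q}
\cQ(b)=-\sum_{\nu\in\Lambda}|b_\nu|^4+\sum b_{\nu_1}\bar b_{\nu_2}b_{\nu_3}\bar b_{\nu_4}.
\end{equation}
The second sum is over the nondegenerate rectangles in $\Lambda$. These are the tuples with $\nu_1+\nu_3=\nu_2+\nu_4$, $|\nu_1|^2+|\nu_3|^2=|\nu_2|^2+|\nu_4|^2$ and $\nu_1\ne\nu_2,\nu_4$.

\begin{thm}[{\cite[Section 2]{CKSTT}}]\label{toy}
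Let $s>1$ and $K_1>0$. There are a finite set $\Lambda\subset\Z^2$, a time $T_0>0$ and a solution of $i\dot b_\nu=\frac12\,\partial\cQ/\partial\bar b_\nu$, $\nu\in\Lambda$, such that
$$\sum_\Lambda|\nu|^{2s}|b_\nu(T_0)|^2>K_1\sum_\Lambda|\nu|^{2s}|b_\nu(0)|^2 .$$
\end{thm}

This combines the construction of the frequency set in \cite{CKSTT} with the instability of the toy model proved there. The sign convention of that paper is recovered by complex conjugation.

\subsection{Hilbert's irreducibility theorem}

We use the following special case.

\begin{thm}[{\cite[Chapter 9]{La}}]\label{hilbert}
Consider finitely many polynomials in $\Q[x_1,\dots,x_n]$, none of which is a square in this ring. The rational points at which none of them takes a value that is a square in $\Q$ are dense in $\R^n$.
\end{thm}

\subsection{Bloch norms}

For $s>1$ and $q\in\{1,2\}$, set
$$[f](k)=\Big(\sum_{n\in\Z^2}\la n+k\ra^{2s}|\widehat f(n+k)|^2\Big)^{1/2},\qquad\|f\|_{Y_q}=\|[f]\|_{L^q(\R^2/\Z^2)}.$$
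Then $Y_2=H^s$, and both norms are invariant under complex conjugation. On $\R^3$, use the weight $\la(n+k,\xi_3)\ra$ and integrate in $(k,\xi_3)$.

\begin{lem}\label{bloch}
Let $V\in\cA_1$.
\begin{enumerate}
\item[(i)] $\|fg\|_{Y_q}\lesssim\|f\|_{Y_1}\|g\|_{Y_q}$.
\item[(ii)] $\|e^{-itH}f\|_{Y_q}\lesssim\|f\|_{Y_q}$, uniformly in $t$.
\item[(iii)] Let $g\in C^\infty(\T^2)$, $r\ge1$, and let $\Phi$ lie in a bounded subset of $C_c^\infty$. Then $f=\Phi(x/r)e^{ik_0\cdot x}g$ satisfies $\|f\|_{Y_1}\lesssim1$ and $\|f\|_{Y_2}\lesssim r$.
\item[(iv)] Given a flat family and such functions $\Phi_\nu$, let $f=\sum_\nu\Phi_\nu(x/r)e^{ik_0\cdot x}u_\nu$. As $r\to\infty$,
$$C^{-1}\sum_\nu E_\nu^s\|\Phi_\nu\|_{L^2}^2-o(1)\le r^{-2}\|f\|_{H^s}^2\le C\sum_\nu E_\nu^s\|\Phi_\nu\|_{L^2}^2+o(1),$$
where $C$ depends only on $s$ and on a bound for $\|V\|_{\cA_1}$.
\end{enumerate}
On $\R^3$, with the scaling of Section \ref{secapprox}, the factors $r$ and $r^{-2}$ become $r\sqrt{r_3}$ and $(r^2r_3)^{-1}$.
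\end{lem}

\begin{proof}
Since $s>1$, the $\ell^1$ norm in $n$ is controlled by the weighted $\ell^2$ norm. Hence $[fg]\lesssim[f]*[g]$, and (i) follows from Young's inequality.

Let $C_0=1+\|V\|_\infty$. By elliptic regularity and interpolation, the norm defining $[\,\cdot\,](k)$ is equivalent to $\|(H(k)+C_0)^{s/2}\cdot\|_{L^2}$. The constants depend only on $s$ and on a bound for $\|V\|_{\cA_1}$. The second norm is preserved by the linear flow, which gives (ii).

For $g=e_n$, the function in (iii) has Fourier transform $r^2\widehat\Phi(r(\xi-n-k_0))$. Its two norms are $O(\la n\ra^s)$ and $O(r\la n\ra^s)$. Summing the Fourier series of $g$ gives (iii).

For (iv), write $f=\sum_n\Phi^{(n)}(x/r)e^{i(n+k_0)\cdot x}$, where $\Phi^{(n)}=\sum_\nu\widehat u_\nu(n)\Phi_\nu$ decays rapidly in $n$. The summands are asymptotically orthogonal, so
$$r^{-2}\|f\|_{H^s}^2=\sum_n\la n+k_0\ra^{2s}\|\Phi^{(n)}\|_{L^2}^2+o(1).$$
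Apply the norm equivalence to $\sum_\nu\Phi_\nu(y)u_\nu$ for each $y$, and use that the $u_\nu$ are orthonormal eigenfunctions with $E_\nu\ge\frac12$.

On $\R^3$ the proofs are the same, with $H(k)+\xi_3^2$ in place of $H(k)$.
\end{proof}

\end{document}
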